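\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\A{{\mathbb A}}\def\C{{\mathbb C}}\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\B{{\mathcal B}}\def\GG{{\mathcal G}}\def\OO{{\mathcal O}}
\def\h{{\mathfrak h}}\def\bs{\backslash}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}

\title[Ramanujan complexes: existence and finiteness]
{Ramanujan Complexes: Existence in Type $\tilde A$ and Finiteness in Other Types}
\author{Claude}
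\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Lubotzky, Samuels and Vishne on Ramanujan complexes in positive characteristic to lattices of outer type, and we prove a converse. Over any non-archimedean local field, the building of a split simple group which is not of type $A_n$, $B_3$, $D_4$ or $E_6$ has only finitely many Ramanujan quotients. For orthogonal groups of rank at least $20$ it has none.
\end{abstract}

\maketitle

\section{Introduction}

A finite $(q+1)$-regular graph is Ramanujan when its eigenvalues, apart from $\pm(q+1)$, lie in the spectrum of the covering tree. The first infinite families, due to Lubotzky, Phillips and Sarnak \cite{LPS} and to Margulis, came from the tree of $\PGL_2(F)$ for a non-archimedean local field $F$. Cartwright, Sol\'e and \.Zuk \cite{CSZ} carried the notion over to the building of $\PGL_d(F)$. By \cite[Prop.~1.5]{LSV} their definition can be put in a form which makes sense for other groups.

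Let $G$ be a simply connected, absolutely almost simple, unramified $F$-group, with adjoint group $\bar G$ and building $\B$. Put $\GG=\bar G(F)$, and let $K\le\GG$ be the stabilizer of a hyperspecial vertex.

\begin{defn}\label{def}
A cocompact lattice $\Gamma\le\GG$, or the quotient $\Gamma\bs\B$, is called Ramanujan if all the irreducible infinite-dimensional $K$-spherical sub-representations of $L^2(\Gamma\bs\GG)$ are tempered.
\end{defn}

We allow $\Gamma$ to have torsion. Some authors impose the condition on all Iwahori-spherical representations; our negative results then hold a fortiori.

Ramanujan quotients for $\PGL_d(F)$ in positive characteristic were constructed by Li \cite{Li}, by Sarveniazi, and by Lubotzky, Samuels and Vishne. The main result of the latter \cite[Thms.~1.2, 1.3(a)]{LSV} concerns congruence lattices of \emph{inner} type: they are Ramanujan if $d$ is prime, or if the level is prime to a ramified place of the division algebra. The Jacquet-Langlands correspondence assumed there was proved in \cite{BR}, and First \cite{Fi} extended the construction to $\PGL_d$ over division algebras. Recently Dalal, M\'inguez and Zou \cite{DMZ} obtained infinite families for $p$-adic linear and unitary groups, relying on the endoscopic classification. All these groups have absolute type $A$. For $\SO_5$ the Ramanujan property is studied in \cite{FLW}, and families with a weaker density property are given in \cite{EGG}.

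Section 6 of \cite{LSV} raises two further problems. The first is whether the theorem holds for lattices of \emph{outer} type in positive characteristic; unitary groups over function fields are left open in \cite{DMZ} as well. The second is to construct Ramanujan complexes for the other simple groups. We solve the first problem, and show that as a rule the second has no solution in infinite families.

Let $k$ be a global field, $v_0$ a place with $k_{v_0}=F$, and $\A'$ the ring of finite ad\`eles away from $v_0$. Suppose that $G$ is defined and anisotropic over $k$. A lattice of $\GG$ is a \emph{congruence lattice of level $U$} if it contains the image of $G(k)\cap U$, where $U\le G(\A')$ is compact and open.

\begin{thm}\label{T1}
Let $F$ have positive characteristic, and let $\GG$ be $\PGL_d(F)$ or the unramified unitary group $\PU_d(F)$. A congruence lattice of level $U$, of inner or outer type, is Ramanujan in each of the following cases:

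(a) $d$ is prime;

(b) $U$ contains $G(k_\theta)$ for some place $\theta$ at which this group is compact.
\end{thm}

Some condition is needed for composite $d$, by \cite[Thm.~1.3(b)]{LSV}. In the opposite direction we have:

\begin{thm}\label{T2}
Let $F$ be any non-archimedean local field, and let $G$ be split, of type $B_n$ or $C_n$ $(n\ge2)$, $D_n$ $(n\ge5)$, $E_7$, $E_8$, $F_4$ or $G_2$.

(a) Up to conjugacy, the Ramanujan lattices of $\GG$ lie in finitely many commensurability classes.

(b) If the type is not $B_3$, then $\GG$ has only finitely many conjugacy classes of Ramanujan lattices.
\end{thm}

\begin{thm}\label{T3}
If $G$ is split of type $B_n$ with $n\ge18$, or $D_n$ with $n\ge20$, then $\GG$ has no Ramanujan lattice, whatever $F$ is.
\end{thm}

\begin{cor}
Consider the split simple group of a given type other than $B_3$, $D_4$, $E_6$. Its building has infinitely many Ramanujan quotients over some local field if and only if the type is $A_n$.
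\end{cor}

In positive characteristic the groups of Theorem \ref{T2} have no cocompact lattices, since such a lattice would be arithmetic \cite[Ch.~IX]{Ma}, and anisotropic groups over function fields are of type $A$ \cite{Ha}. So Theorems \ref{T2} and \ref{T3} are really about characteristic zero, where cocompact lattices exist for every type.

Burger, Li and Sarnak \cite{BLS} showed how subgroups produce non-tempered spectrum, and their method gives the non-Ramanujan quotients of \cite[Thm.~1.4]{LSV}. It applies to suitable deep subgroups of a given lattice. To reach all lattices, we replace the passage to the limit by an exact statement. Call a reductive subgroup $H\le G$ \emph{large} if the orthogonal complement $\h^\perp$ of its Lie algebra, for the Killing form, contains no regular element of $\Lie G$ over the algebraic closure.

\begin{prop}\label{cover}
Let $G$ be split, $\operatorname{char}F=0$, and $\Gamma\le\GG$ Ramanujan. Let $H\le G$ be a large $F$-subgroup, and $H_1$ the image of $H(F)$ in $\GG$. If $\Gamma\cap H_1$ is cocompact in $H_1$, then for every hyperspecial vertex $o$,
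$$G(F)\,o\subseteq\Gamma H(F)\,o .$$
\end{prop}

In other words, one closed $H$-orbit must pass through all the vertices of a given color. We show that there is usually a closed orbit which is too small for this. For maximal lattices it comes either from an involution or from Siegel's formula. For their subgroups it comes from the fact that $G$ has no factorization $G=MH$ with $M$ proper and reductive.

Theorem \ref{T1} is proved by a different method, which needs no base change. We take the Galois parameter of V.~Lafforgue, and compare its weights at $\theta$ with the unitary dual at an unramified place. Weights of these parameters were used earlier in \cite{GHS}, and together with the unitary dual in \cite{CH}.

Section \ref{local} contains the proof of Proposition \ref{cover}, and Section \ref{global} sets up the arithmetic. In Section \ref{para} we treat maximal lattices and prove Theorem \ref{T3}. Theorem \ref{T2} is proved in Section \ref{sub}, and Theorem \ref{T1} in Section \ref{outer}.

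\section{Large subgroups and representations of the local group}\label{local}

In Sections \ref{local}--\ref{sub}, $F$ has characteristic zero and $G$ is split over $F$.

\subsection{Examples of large subgroups}

We use three results of Kostant \cite{Kos}. The centralizer of a regular element $y$ is abelian. It is spanned by the gradients at $y$ of the invariant polynomials. Finally, if $\mathfrak b$ is a Borel subalgebra and $f$ is a sum of non-zero root vectors for all the negative simple roots, then $f+\mathfrak b$ consists of regular elements.

Let $\alpha$ be the highest root in types $E_7,E_8$, and the highest short root in types $F_4$ and $C_n$ $(n\ge3)$. Put $\tau=\alpha^\vee(-1)\in G$. Its centralizer is connected, of type $A_1D_6$, $A_1E_7$, $B_4$ and $C_2C_{n-2}$ respectively.

\begin{lem}\label{large}
The following subgroups are large:

(a) $\Spin_{2n}\le\Spin_{2n+1}$ $(n\ge2)$, $\ \Spin_{2n-2}\le\Spin_{2n}$ $(n\ge5)$, and $\SL_3\le G_2$;

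(b) the centralizer of $\tau$.
\end{lem}

\begin{proof}
(a) Regularity is an open condition, so it suffices that a generic $y\in\h^\perp$ have a non-abelian centralizer. In the orthogonal cases let $W$ be the line or plane fixed by $H$. Then $y$ maps $W^\perp$ into $W$. Hence it commutes with the orthogonal algebra of $(W+yW)^\perp$, a non-degenerate space of dimension at least $3$. For $G_2$, the space $\h^\perp$ is the sum of the standard representation of $\SL_3$ and its dual, and a generic vector is fixed by a copy of $\SL_2$.

(b) Here $\h^\perp$ is the $(-1)$-eigenspace of $\tau$. In these types all invariant polynomials are even, so their gradients at $y\in\h^\perp$ lie in $\h^\perp$. If $y$ were regular, $\operatorname{ad}y:\h\to\h^\perp$ would therefore be injective. But $(\dim\h,\dim\h^\perp)$ equals $(69,64)$, $(136,112)$, $(36,16)$ or $(2n^2-7n+16,\,8n-16)$, and the first entry is always the larger.
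\end{proof}

\subsection{Generic representations}

For symmetric subgroups the next lemma is due to D.~Prasad, and for spherical ones see the appendix by Sakellaridis \cite{Pr}. We use the same reduction to orbits.

\begin{lem}\label{nongen}
If $H$ is large, then no quotient of $C_c^\infty(\GG/H_1)$ is generic.
\end{lem}

\begin{proof}
Let $\mathfrak n=[\mathfrak b,\mathfrak b]$ and $N=\exp\mathfrak n(F)$. A generic character of $N$ has the form $\psi(\exp y)=\psi_0(\langle f,y\rangle)$, with $f$ as above. Let $g\in\GG$ and $\h'=\operatorname{Ad}(g)\h$. If $f$ were orthogonal to $\mathfrak n\cap\h'$, we would have $f\in\mathfrak b+\h'^\perp$, and $\h'^\perp$ would contain a regular element. So $\psi$ is non-trivial on $N\cap gH_1g^{-1}$ for every $g$. Thus no double coset $NgH_1$ carries a non-zero distribution which is $\psi$-equivariant on the left and $H_1$-invariant on the right. By \cite[6.9, 6.15]{BZ}, neither does $\GG$.
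\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
The hyperspecial vertices are conjugate under $\GG$, so we may assume that $K$ is the stabilizer of $o$. For $\varphi\in C_c^\infty(\GG/H_1)$ put
$$\Theta_\varphi(g)=\sum_{z\in\Gamma H_1/H_1}\varphi(g^{-1}z).$$
The sum is finite because $\Gamma\cap H_1$ is cocompact in $H_1$, and $\varphi\mapsto\Theta_\varphi$ is a $\GG$-map to $C^\infty(\Gamma\bs\GG)$. By Lemma \ref{nongen} its image is orthogonal to every generic irreducible summand.

The unitary unramified principal series of a split adjoint group are irreducible \cite{Ke}, so tempered spherical representations are generic. Let $\varphi$ be the characteristic function of $KH_1/H_1$. Since $\Gamma$ is Ramanujan, $\Theta_\varphi$ lies in a sum of finite-dimensional representations, on which $G(F)$ acts trivially. Hence $\Theta_\varphi(g)=\Theta_\varphi(1)>0$ for $g\in G(F)$. This says that the image of $g$ lies in $\Gamma H_1K$.
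\end{proof}

\section{From local to global}\label{global}

From here to the end of Section \ref{sub}, the type of $G$ is one of those in Theorem \ref{T2}.

\subsection{Arithmetic lattices}

Let $\Gamma\le\GG$ be a lattice. By the arithmeticity theorem \cite[Ch.~IX]{Ma} there are a totally real field $k$, a place $v_0$ with $k_{v_0}=F$, and a $k$-structure on $G$, compact at all real places, for which $\Gamma$ is an arithmetic subgroup of $\bar G(k)$; see also \cite[\S1]{BP}. By strong approximation, $G(k)$ is dense in $G(\A')$.

For each finite place $v\ne v_0$ choose a point $x_v$ in the building of $G$ over $k_v$. For almost all $v$ let it be the hyperspecial vertex defined by some fixed integral model. We call the stabilizer $\Gamma(x)\le\bar G(k)$ of the family $x=(x_v)$ a \emph{parahoric lattice}. We write $P_v$ for the stabilizer of $x_v$ in $G(k_v)$, and $S$ for the finite set of places where $x_v$ is not a hyperspecial vertex.

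The group $\Gamma$ is finitely generated and is bounded at each $v\ne v_0$, so it lies in a parahoric lattice. Moreover, a lattice containing a Ramanujan lattice is Ramanujan. Theorem \ref{T2}(a) is therefore a consequence of the following.

\begin{thm}\label{parfin}
The group $\GG$ has only finitely many conjugacy classes of Ramanujan parahoric lattices, counting all $k$ and all $k$-structures together.
\end{thm}

\subsection{Densities}

Suppose a subset $Z$ of an orbit $G(F)o$ is invariant under an arithmetic subgroup $\Lambda\le G(k)$. Its \emph{density} is the measure of $\{g: go\in Z\}$ in the probability space $\Lambda\bs G(F)$. This does not depend on $\Lambda$ or on the base point, and it is preserved under translation by $\bar G(k)$.

\begin{cor}\label{dens}
Let $\Gamma$ be Ramanujan, $\Gamma'\le\Gamma$ a subgroup of index $e$, $H$ a large $k$-subgroup and $o$ a hyperspecial vertex. Then $\Gamma'H(F)o\cap G(F)o$ has density at least $1/e$.
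\end{cor}

\begin{proof}
As $H$ is $k$-anisotropic, Proposition \ref{cover} applies. So $G(F)o$ is covered by $e$ translates of $Z=\Gamma'H(F)o$. Every $G(F)$-orbit which meets $Z$ is a $\Gamma'$-translate of $G(F)o$, so $Z$ has the same density in all such orbits.
\end{proof}

\section{Parahoric lattices}\label{para}

In this section $\Gamma=\Gamma(x)$ is a Ramanujan parahoric lattice. We regard $C_2$ as $B_2$.

\subsection{Types $C_n$ $(n\ge3)$, $E_7$, $E_8$ and $F_4$}

\begin{lem}\label{invol}
Some element of $G(k)$, geometrically conjugate to $\tau$, fixes all the $x_v$.
\end{lem}

\begin{proof}
Let $G_0$ be the split $k$-group. The diagram has no symmetries, so $G$ is the twist of $G_0$ by a class $\xi\in H^1(k,\bar G_0)$. Let $\bar M\le\bar H\le\bar G_0$ be the images of the centralizers of $\alpha^\vee$ and of $\tau$.

At a finite place, $\xi_v$ comes from the Levi subgroup $\bar M$. Indeed, in types $E_8$ and $F_4$ it is trivial. In types $C_n$ and $E_7$, $\bar M$ is obtained by deleting node $2$, respectively node $1$, in Bourbaki's numbering. This node is distinguished in the Tits index of the unique non-split form. At a real place, $\xi_v$ comes from $\bar H$, since the standard compact and split conjugations both fix $\tau$. This gives classes $\eta_v\in H^1(k_v,\bar H)$ mapping to $\xi_v$, almost all trivial.

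For a split semisimple group, $H^1$ at a finite place is the fundamental group, and a family of local classes is global exactly when its invariants add up to zero \cite[1.2, 2.6]{Kot}. So there is $\eta\in H^1(k,\bar H)$ with components $\eta_v$ for all $v\ne v_0$. Its image in $H^1(k,\bar G_0)$ agrees with $\xi$ away from $v_0$, and hence at $v_0$ too. By the Hasse principle for adjoint groups \cite[Thm.~6.22]{PR}, this image is $\xi$.

After twisting by $\eta$, the element $\tau$ lies in $G(k)$, and it lies in a $k_v$-split torus for each finite $v\ne v_0$. Having finite order, it fixes an apartment pointwise. So $\{g\in G(k_v): g\tau g^{-1}\in P_v\}$ is open and non-empty, and it contains $P_v$ for almost all $v$. Strong approximation finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parfin} in these types]
Let $\tau$ be as in Lemma \ref{invol}, with centralizer $H$. It defines a non-trivial element of $\Gamma$, and it fixes a point of $\B$. So it moves some hyperspecial vertex $o$ by at most twice the diameter of a chamber, and it moves every vertex of $H(F)o$ by the same amount. By Lemma \ref{large} and Proposition \ref{cover}, each point of $\B$ is then moved a distance at most $R$ by a non-trivial element of $\Gamma$, where $R$ depends only on $\B$.

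Gelander and Levit \cite[Thm.~1.1 and \S3]{GeL} proved that for any sequence of pairwise non-conjugate lattices $\Gamma_i\le\GG$, and any compact $C\subset\GG$, the proportion of $g\in\Gamma_i\bs\GG$ with $g^{-1}\Gamma_ig\cap C\subseteq\{1\}$ tends to $1$. So no such sequence consists of Ramanujan parahoric lattices.
\end{proof}

\subsection{Types $B_n$, $G_2$ and $D_n$: a quadratic map}

In each remaining case $G$ preserves a quadratic map $\phi:V\to J$ of $k$-vector spaces. We normalize local Haar measures by a bilinear form. At finite places this means that a lattice $L$ with dual $L^\#$ has volume $[L^\#:L]^{-1/2}$.

\smallskip
{\bf Case B} (types $B_n$, $G_2$). The group $\bar G$ acts on a totally positive quadratic space $(V,Q)$ of odd dimension $N=2n+1$, or $N=7$ for $G_2$. Put $J=k$ and $\phi=Q$. On $V$ we use the form $B(y,y')=Q(y+y')-Q(y)-Q(y')$, and on $J$ the usual measure.

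\smallskip
{\bf Case D} (type $D_n$, $n\ge5$). Here $G$ is the spin group of a skew-Hermitian form $h$ on $V=D^n$, where $D$ is a quaternion algebra, possibly split. Put $N=2n$ and $J=D/k$, and let $\phi(y)$ be the class of any $z$ with $h(y,y)=z-\bar z$. We use the forms $\operatorname{Trd}h$ on $V$ and $\operatorname{Trd}(zz')$ on $D$, and the quotient measure on $J$.

If $D_v$ is split, there are a quadratic space $(W,Q)$ of dimension $N$ and measure-preserving identifications
$$V_v=W\oplus W,\qquad J_v=k_v^3,\qquad\phi(y_1,y_2)=(Q(y_1),B(y_1,y_2),Q(y_2)).$$
This applies at every real place, where we take $Q$ positive definite.

\smallskip
In both cases put $a=\dim V$, $b=\dim J$ and $\kappa=a/2b$. Let $x_{v_0}=o$ be a hyperspecial vertex. At a finite place $v$ let $\OO$, $\varpi$ and $q=q_v$ denote the valuation ring, a uniformizer and the size of the residue field.

For lattices $L_v\subset V_v$ and $M_v\subset J_v$ with $\phi(L_v)\subseteq M_v$, set
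$$\Omega_v(m)=\{y\in L_v:\ \phi(y)=m,\ d\phi_y(L_v)=M_v\}.$$
Call the pair \emph{admissible} if $L_v$ is preserved by all isometries fixing $x_v$, and $\Omega_v(m)\ne\emptyset$ for all $m\in M_v$. The second condition holds whenever $\phi:L_v\to M_v$ has an affine section. Let $\sigma_vq^{a-b}$ be the largest number of residue classes modulo $\varpi L_v$ met by a set $\Omega_v(m)$, and put
$$w_v=\sigma_v\vol(L_v)/\vol(M_v)^\kappa .$$
This number is unchanged if $\phi$ and $M_v$ are multiplied by a scalar, the measure on $V_v$ being rescaled accordingly.

\subsection{The local estimate}

\begin{lem}\label{loc}
There are admissible pairs, coming from global lattices $L\subset V$ and $M\subset J$, for which $w_v$ has the following upper bounds:
$$
\begin{array}{c|c|c}
 & v\notin S & v\in S\\ \hline
\text{Case B} & |2|_v^{1/2}(1+q^{-2}) & |2|_v^{1/2}\cdot2q^{-1/2}\\
\text{Case D} & (1+q^{-2})(1+q^{-3}) & \max(3q^{-1},\,8q^{-5/3})
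\end{array}
$$
\end{lem}

\begin{proof}
We first record three counting facts over $\F_q$.

(i) If a quadratic form in $N$ variables splits off $j\ge1$ hyperbolic planes, then an equation $Q(y)+(\text{linear})=c$ has at most $q^{N-1}(1+q^{1-j})$ solutions. To see this, fix the other variables and remove the linear term by a translation.

(ii) The restriction of such a form to a hyperplane splits off $j-1$ hyperbolic planes. Choosing $y_1$ and then $y_2$, we find for $j\ge2$ that a fiber of $(Q(y_1),B(y_1,y_2),Q(y_2))$ has at most $q^{2N-3}(1+q^{1-j})(1+q^{2-j})$ points where the differential is onto.

(iii) By B\'ezout's theorem, any three quadratic equations in $a$ variables have at most $8q^{a-3}$ solutions where the differential is onto.

Next we recall the building of a quadratic space \cite{BT}, whose description is valid in every residue characteristic. The point $x_v$ is an additive norm $\nu$ satisfying $v(Q(y))\ge2\nu(y)$ and $v(B(y,y'))\ge\nu(y)+\nu(y')$. For a suitable Witt decomposition, with hyperbolic pairs $e_i,f_i$ and anisotropic part $V_0$,
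\begin{equation}\label{norm}
\nu\Big(\sum(e_ia_i+f_ib_i)+y_0\Big)=\min\big(v(a_i)+t_i,\ v(b_i)-t_i,\ \tfrac12v(Q(y_0))\big).
\end{equation}
Rescaling and exchanging $e_i,f_i$, we may assume $0\le t_i\le\frac12$. Let $r_0$, $r_*$, $r_1$ be the numbers of indices with $t_i=0$, $0<t_i<\frac12$, $t_i=\frac12$. The isometries fixing $x_v$ preserve the balls
$$Y_-=\{\nu>-\tfrac12\},\quad Y_0=\{\nu\ge0\},\quad Y_+=\{\nu>0\},\quad Y_1=\{\nu\ge\tfrac12\}.$$
Equip $Y_-,Y_0$ with $Q$, and $Y_+,Y_1$ with $Q/\varpi$. All four forms are integral. The lattices $Y_0$, $Y_+$, $Y_1$ split off $r_0$, $r_*+r_1$, $r_1$ unimodular hyperbolic planes respectively.

\smallskip
\emph{Case B.} For $G_2$ we view $x_v$ in the building of $\SO(V)$. It is hyperspecial there if and only if it is so for $G_2$, because the weights of $V$ generate the root lattice of $G_2$.

Scale $Q$ locally so that $V_0$ represents $1$. The Witt index is positive. Take $(L_v,M_v)=(Y_0,\OO)$ if $r_0>0$, and $(Y_+,\varpi\OO)$ otherwise. A unimodular hyperbolic pair gives the section $m\mapsto f+me$. If $v\notin S$, then $Y_0$ has unit half-discriminant. Its volume is $|2|_v^{1/2}$, and the usual count for a non-degenerate form of odd dimension $N\ge5$ gives $\sigma_v\le1+q^{-2}$.

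Conversely, a unit half-discriminant forces $\dim V_0=1$. By our scaling it cannot occur for $Y_+$. For $Y_0$ it forces all $t_i=0$, so that $x_v$ is hyperspecial. Hence for $v\in S$ the rescaled volume is at most $|2|_v^{1/2}q^{-1/2}$, and $\sigma_v\le2$ by (i).

\smallskip
\emph{Case D, with $D_v$ split.} Apply \eqref{norm} to $W$, whose Witt index is at least $3$. Two hyperbolic pairs give the section
\begin{equation}\label{section}
(m_1,m_2,m_3)\mapsto(f_1+m_1e_1,\ e_2+m_3f_2+m_2e_1).
\end{equation}
The point $x_v$ is hyperspecial exactly when $Y_0$ or $Y_1$ is unimodular. In that case let $Y$ be this lattice, and take $L_v=Y\oplus Y$ and $M_v=\OO^3$ for the rescaled form. Then (ii), with $j\ge4$, gives the bound.

Let $v\in S$. If $r_*\ge2$, take $L_v=Y_-\oplus Y_+$ and $M_v=\OO\oplus\OO\oplus\varpi\OO$. Two indices with $0<t_i<\frac12$ give a section \eqref{section}. We have $\vol(L_v)\le q^{-n}$, $\vol(M_v)=q^{-1}$ and $\kappa=2n/3$, so $w_v\le8q^{-n/3}$ by (iii).

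If $r_*\le1$, then $r_0\ge2$, or $r_1\ge2$, or $r_0=r_*=r_1=1$. Take $Y=Y_0$, $Y_1$ or $Y_+$ accordingly. This lattice splits off two hyperbolic planes and is not unimodular. For $L_v=Y\oplus Y$ and $M_v=\OO^3$ we get $\vol(L_v)\le q^{-1}$, and $\sigma_v\le3$ by (ii).

\smallskip
\emph{Case D, with $D_v$ a division algebra.} Let $\OO_D\supset\mathfrak P$ be its maximal order and maximal ideal. By \cite{BT}, the description \eqref{norm} holds with $h,\phi$ in place of $B,Q$, using the quotient valuation on $D_v/k_v$. The valuation of $D_v$ takes values in $\frac12\mathbb Z$, so we may assume $0\le t_i\le\frac14$. The Witt index is positive, since anisotropic forms have rank at most $3$.

If $t_1=0$, let $L_v=\{\nu\ge0\}$ and let $M_v$ be the image of $\OO_D$. Then $h(L_v,L_v)\subseteq\OO_D$, so $\vol(L_v)\le q^{-n}$, while $\vol(M_v)=q^{-1}$. If $t_1>0$, let $L_v=\{\nu>0\}$ and let $M_v$ be the image of $\mathfrak P$. Then $h(L_v,L_v)\subseteq\mathfrak P$, so $\vol(L_v)\le q^{-2n}$, while $\vol(M_v)=q^{-2}$. Both pairs are admissible because $\phi(e_1+f_1z)=z$, and $w_v\le8q^{-n/3}$ by (iii).

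\smallskip
For almost all $v$, the scalings and identifications can be chosen compatibly with fixed integral structures on $V$ and $J$. The pairs then come from global lattices.
\end{proof}

\subsection{Siegel's formula}

For the rest of this section $d=[k:\Q]$, and $\Delta$ is the discriminant of $k$. At a real place, an element of $J$ is a real number in Case B and a binary quadratic form in Case D. Write $m\gg0$ if $m$ is positive definite at all real places. For such $m$ let $\|m\|$ be the product over these places of $m$ in Case B, and of $(m_1m_3-m_2^2/4)^{3/2}$ in Case D. The next lemma adapts an argument of Chalk \cite{Ch}.

\begin{lem}\label{chalk}
There is $m\in M$ with $m\gg0$ and $\|m\|\le\Delta^{b/2}\prod_v\vol(M_v)^{-1}$.
\end{lem}

\begin{proof}
The right side is the covolume of $M$ in $J\otimes_\Q\R$. The values of $\|\cdot\|$ on $M$ form a discrete set, so we can choose $m\gg0$ with $\|m\|$ minimal. Consider the symmetric convex set $\{u: m\pm u\gg0\}$. By a change of variables taking $m$ to the identity, its volume is $2^d\|m\|$ in Case B and $(8\pi/3)^d\|m\|$ in Case D, so it is at least $2^{bd}\|m\|$. The same change of variables shows that $\|m+u\|\,\|m-u\|<\|m\|^2$ for every $u\ne0$ in the set. By minimality no such $u$ lies in $M$, and Minkowski's theorem gives the bound.
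\end{proof}

Put $c_N=(2\pi)^{N/2}/(\frac N2-1)!$. Let $c=c_N$ in Case B, and $c=c_Nc_{N-1}/\sqrt2$ in Case D. Let $\Gamma'\le\Gamma$ consist of the elements represented by $k$-isometries of $V$, and let $e$ be its index.

\begin{prop}\label{siegel}
We have $1\le e\,c^d\Delta^{-a/4}\prod_vw_v$.
\end{prop}

\begin{proof}
Take $m$ as in Lemma \ref{chalk}, and let $X=\phi^{-1}(m)$. This is a homogeneous space of $G$. Its stabilizers are forms of the groups in Lemma \ref{large}(a), so they are large, semisimple and simply connected. It has points over every completion. By the Hasse principle \cite[Ch.~6]{PR}, $X(k)$ is non-empty, and $G(k)$ and $G(\A)$ are transitive on $X(k)$ and $X(\A)$. Put
$$\Omega=X(k\otimes\R)\times\prod_v\Omega_v(m),\qquad\Theta(g)=\#\{y\in X(k):g^{-1}y\in\Omega\}.$$
Siegel's formula, in Weil's form \cite[Ch.~IV]{We}, says that the mean value $r$ of $\Theta$ on $G(k)\bs G(\A)$ is the Tamagawa measure of $\Omega$. (It follows by unfolding, as $G$ and the stabilizer have Tamagawa number $1$.) The local measures on $X$ are the quotients of those on $V$ by those on $J$.

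By Hensel's lemma, $\Omega_v(m)$ has measure at most $\sigma_v\vol(L_v)/\vol(M_v)$. The real sphere $Q=t$ in dimension $N$ has measure $c_Nt^{N/2-1}$. In Case D, a real fiber therefore has measure
$$c_Nm_1^{N/2-1}\cdot(2m_1)^{-1/2}\cdot c_{N-1}\Big(m_3-\frac{m_2^2}{4m_1}\Big)^{(N-3)/2}.$$
In both cases the real places contribute $c^d\|m\|^{\kappa-1}$. Using Lemma \ref{chalk},
$$r\le\Delta^{-(a-b)/2}\,c^d\,\|m\|^{\kappa-1}\prod_v\sigma_v\frac{\vol(L_v)}{\vol(M_v)}\le c^d\Delta^{-a/4}\prod_vw_v .$$

It remains to show that $r\ge1/e$. By strong approximation some $z\in X(k)$ lies in $\Omega_v(m)$ for all finite $v\ne v_0$. Translating $o$ and $L_{v_0}$ by an element of $G(F)$, we may assume this at $v_0$ too. Let $H$ be the stabilizer of $z$.

Suppose that $g\in G(F)$ satisfies $go=\gamma g'o$, where $g'\in H(F)$ and $\gamma$ is an isometry representing an element of $\Gamma'$. Then $g^{-1}\gamma g'$ fixes $o$, so $g^{-1}\gamma z\in\Omega_{v_0}(m)$. Also $\gamma z\in\Omega_v(m)$ for $v\ne v_0$, so $\Theta(g)\ge1$. By strong approximation again, $r$ is the mean of $\Theta$ on $(G(k)\cap\prod P_v)\bs G(F)$. Corollary \ref{dens} now gives $r\ge1/e$.
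\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}, and end of the proof of Theorem \ref{parfin}]
From $c_1=\sqrt2$, $c_2=2\pi$ and $c_{N+2}=4\pi c_N/N$ we find
$$c_5<75,\qquad c_N<540\ \text{ for all }N,\qquad c_{37}<0.4,\qquad c_{39}c_{40}<0.011,$$
and $c_{N+2}<c_N$ for $N\ge13$. Below we use that at most $d$ places lie over each prime, that $\prod_p(1+p^{-2})<1.52$, and that $\prod_p(1+p^{-2})(1+p^{-3})<1.8$.

In Case B we have $e=1$ and $\prod_v|2|_v=2^{-d}$. The factor $2q^{-1/2}$ exceeds $1$ only for $q=2,3$, and the product of these two values is less than $1.64$. Lemma \ref{loc} and Proposition \ref{siegel} give
\begin{equation}\label{B}
1\le(1.8\,c_N)^d\,\Delta^{-N/4}\prod_{v\in S,\ q_v\ge5}2q_v^{-1/2}.
\end{equation}

In Case D the elements of $\Gamma$ are represented by similitudes, and the multiplier embeds $\Gamma/\Gamma'$ in $k^\times/k^{\times2}$. A similitude fixing a hyperspecial vertex at $v$ has a multiplier of even valuation at $v$. Hence $e\le2^{d+|S|+1}h_k$, where $h_k$ is the class number. We have $h_k\le\Delta$: for $d\ge2$, Minkowski's bound gives $h_k\le(d!/d^d)^2\zeta(2)^d\Delta\le\Delta$. The function $\beta(q)=\max(6q^{-1},16q^{-5/3})$ is decreasing, with $\beta(7)<1$ and $\beta(2)\beta(3)\beta(5)<15.6$. As $\sqrt2\cdot1.8\cdot15.6<40$, we obtain
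\begin{equation}\label{D}
1\le2\,(40\,c_{2n}c_{2n-1})^d\,\Delta^{1-n}\prod_{v\in S,\ q_v\ge7}\beta(q_v).
\end{equation}

Inequality \eqref{B} is impossible for $N\ge37$, and \eqref{D} is impossible for $n\ge20$. This proves Theorem \ref{T3}.

Totally real fields of large degree satisfy $\Delta>60^d$ \cite{Od}. Since
$$1.8\cdot75<60^{5/4},\qquad1.8\cdot540<60^{7/4},\qquad40\cdot540^2<60^4,$$
the inequalities bound $d$, then $\Delta$, and then $q_v$ for $v\in S$. So there are finitely many choices for $k$, $v_0$ and $S$. The $k$-group $G$ is unramified at the finite places outside $S$, so by Hermite's theorem and the Hasse principle there are finitely many choices for it too.

For a fixed $G$, the hyperspecial subgroups of $G(k_v)$ all have the same volume, and at a place of $S$ there are finitely many possible volumes of $P_v$. The covolume of $\Gamma$ is therefore bounded. Finally, $\GG$ has finitely many conjugacy classes of lattices of bounded covolume \cite{BP}, \cite{GeL}.
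\end{proof}

\section{Proof of Theorem \ref{T2}}\label{sub}

Part (a) follows from Theorem \ref{parfin}. For (b), assume that the type is not $B_3$. By Theorem \ref{parfin} it suffices to fix a parahoric lattice $\Gamma_0=\Gamma(x)$ and to bound the index of its Ramanujan sublattices, since $\Gamma_0$ is finitely generated. Fix a large $k$-subgroup $H$ as in Section \ref{para}. Constants may now depend on $\Gamma_0$ and $H$.

\subsection{Dense orbits}

\begin{lem}\label{fact}
Let $H'\le G'$ be groups over a field $\Phi$ of characteristic zero which become $H^t\le G^t$ over the algebraic closure. Let $M$ be a proper $\Phi$-subgroup of $G'$ with a dense orbit on $G'/H'$. Then $M$ is not reductive, and it lies in a proper parabolic $\Phi$-subgroup.
\end{lem}

\begin{proof}
By Onishchik \cite{On}, a simple group is a product of two proper reductive subgroups only in types $A_{2n-1}$, $B_3$ and $D_n$. For $D_n$ with $n\ge5$, one factor is $\Spin_{2n-1}$ and the other is transitive on a sphere in the natural representation. So our $H$ is never a factor.

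Suppose that $M$ is reductive. We may assume that it is connected and that $\Phi$ is algebraically closed. Generic double cosets of reductive subgroups are closed \cite{Lu}, so $G'=MH'$. By the previous paragraph $M$ projects onto every factor. As $M$ is proper, its projection to some pair of factors is, modulo the center, the graph of an automorphism $\sigma$. Then $G=H\sigma(H)$, which is again impossible. The last assertion follows from the theorem of Borel and Tits \cite{BoT}, applied to the unipotent radical of $M$.
\end{proof}

\subsection{Orbits of the level}

Let $\Gamma\le\Gamma_0$ be Ramanujan, and let $\Lambda$ be its preimage in $G(k)$. The image of $\Lambda$ is normal in $\Gamma$. Its index is at most $e_0$, the corresponding index for $\Gamma_0$. Let $U$ be the closure of $\Lambda$ in $P=\prod P_v$; it is open.

For our types the congruence kernel is central and the Margulis-Platonov conjecture holds \cite[Ch.~9]{PR}. As $G$ is isotropic at the finite place $v_0$, the kernel is trivial \cite[Thms.~2, 3]{PrR}. Hence $\Lambda=G(k)\cap U$, and we have to bound $[P:U]$.

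For a prime $p$, let $G_p$ and $H_p$ be the products, over the places $v\ne v_0$ dividing $p$, of the restrictions of scalars of $G$ and $H$ from $k_v$ to $\Q_p$. Let $P_p$ and $U_p$ be the projections of $P$ and $U$ to $G_p(\Q_p)$. Let $\mu_p$ be the invariant measure on $X_p=G_p(\Q_p)/H_p(\Q_p)$ for which the $P_p$-orbit of the base point has measure $1$.

\begin{lem}\label{orb}
There is $\epsilon>0$, independent of $\Gamma$ and $p$, such that $\mu_p(U_py)\ge\epsilon$ for all $y\in X_p$.
\end{lem}

\begin{proof}
It suffices to bound from below the measure $\mu=\prod\mu_p$ of the $U$-orbits in $G(\A')/H(\A')$. By strong approximation, each orbit contains the class of some $\gamma\in G(k)$. Up to a fixed constant its measure is $\vol(U)/\vol(U_\gamma)$, where $U_\gamma=\gamma^{-1}U\gamma\cap H(\A')$.

Fix $o$, with stabilizer $K'$ in $G(F)$. Apply Corollary \ref{dens} to $\gamma H\gamma^{-1}$ and $\gamma o$. It shows that $\Lambda\bs\Lambda\gamma H(F)K'$ fills at least $1/e_0$ of $\Lambda\bs G(F)$. The volume of the former set is at most
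$$\frac{\vol(K')}{\vol(K'\cap H(F))}\,\vol\big((H(k)\cap U_\gamma)\bs H(F)\big)\le\frac{C_1}{\vol(U_\gamma)},$$
because $H(k)\bs H(\A)$ has finite volume. The volume of the latter is $C_2/\vol(U)$, by strong approximation. So $\vol(U)/\vol(U_\gamma)\ge C_2/(e_0C_1)$.
\end{proof}

\begin{lem}\label{smallp}
For each $p$, only finitely many groups $U_p$ occur.
\end{lem}

\begin{proof}
Otherwise there is a sequence of distinct $U_p$ whose images in every finite quotient of $P_p$ are eventually constant. Let $C\le P_p$ be the closed subgroup with these limiting images. If $C$ were open, its Frattini subgroup would be open, and the sequence would eventually equal $C$. So $C$ is not open. A Zariski dense compact subgroup of a semisimple $\Q_p$-group is open, so $C$ lies in a proper algebraic $\Q_p$-subgroup $M$ of $G_p$.

Each neighborhood of $C$ contains members of the sequence. By Lemma \ref{orb} and outer regularity, $\mu_p(Cy)\ge\epsilon$ for all $y\in X_p$. In particular $M$ has a dense orbit. By Lemma \ref{fact}, $C$ lies in a proper parabolic subgroup. Let $M'$ be a Levi factor of it, and $C'$ the projection of $C$ to $M'$.

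Choose a central $g\in M'(\Q_p)$ which contracts the unipotent radical. The orbits of $g^iCg^{-i}$ also have measure at least $\epsilon$, and these groups eventually lie in any given neighborhood of $C'$. So $\mu_p(C'y)\ge\epsilon$, and the reductive group $M'$ has a dense orbit. This contradicts Lemma \ref{fact}.
\end{proof}

\begin{lem}\label{largep}
There is $p_0$, independent of $\Gamma$, such that $U_p=P_p$ for $p>p_0$.
\end{lem}

\begin{proof}
For large $p$ all our data have good reduction, and we keep the letters $G_p,H_p$ for the reduced $\F_p$-groups. Let $A$ be the image of $\Gamma$ in $\bar G_p(\F_p)$. Suppose that for infinitely many $p$ there is a $\Gamma$ for which $A$ does not contain the image of $G_p(\F_p)$.

Then $A$ lies in a proper algebraic $\F_p$-subgroup $M_p$ of bounded degree. Indeed, by Nori \cite[Thm.~B]{No}, the elements of order $p$ in $A$ are those of $R(\F_p)$, for a connected group $R$ which is generated by exponentials and normalized by $A$. If $\Lie R$ is not an ideal, take its normalizer. Otherwise $R$ omits an $\F_p$-simple factor, and the image of $A$ in this factor has order prime to $p$. By Jordan's theorem this image is trivial, or it has a non-trivial conjugacy class of bounded size. Take the preimage of the trivial group or of the stabilizer of that class.

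By Lemma \ref{orb}, the $M_p$-orbit of the base point contains a fixed positive proportion of the $\F_p$-points of $G_p/H_p$. (Here we replace $M_p$ by its preimage in $G_p$.) The closure of the orbit has bounded degree, so the orbit is dense for large $p$. As the degrees are bounded, the $M_p$ define an algebraic group over an ultraproduct of the fields $\F_p$, to which Lemma \ref{fact} applies. By \L o\'s's theorem, infinitely many $M_p$ lie in proper parabolic $\F_p$-subgroups.

For such $p$ there is $v\mid p$ such that $\Gamma$ stabilizes a facet of positive dimension having $x_v$ as a vertex. So $\Gamma$ fixes a point $x_v'\ne x_v$, which we take so close to $x_v$ that its stabilizer fixes $x_v$. Replacing $x_v$ by $x'_v$ gives a parahoric lattice between $\Gamma$ and $\Gamma_0$. It is Ramanujan, and by strong approximation its index in $\Gamma_0$ exceeds $p$. This contradicts Theorem \ref{parfin}.

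Thus for large $p$ the group $A$ contains the image of $G_p(\F_p)$. Now $G_p(\F_p)$ is perfect and is generated by elements of order $p>e_0$. It follows that $U_p$ maps onto $G_p(\F_p)$. For large $p$, no proper closed subgroup of $P_p$ does so \cite[Thm.~1.3]{Va}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b)]
For $p>p_0$ the simple quotients of $P_p$ are groups of Lie type in characteristic $p$, by the last sentence of the previous proof. By Lemmas \ref{smallp} and \ref{largep} there is $p_1\ge p_0$ such that, for $p>p_1$, none of them is a composition factor of any $U_\ell$ with $\ell\ne p$. So none is a quotient of the projection of $U$ to $\prod_{\ell\ne p}P_\ell$. Goursat's lemma gives $U\supseteq P_p$ for all $p>p_1$.

For $p\le p_1$ fix an open normal pro-$p$ subgroup $P_p^1\le P_p$. The group $U\cap\prod_{p\le p_1}P^1_p$ is pronilpotent, so it is the product of its projections. These have bounded index in the $U_p$, and hence in the $P_p$ by Lemma \ref{smallp}. So $[P:U]$ is bounded.
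\end{proof}

\section{Outer forms in positive characteristic}\label{outer}

Now $k$ is a function field, and $G$ is an anisotropic $k$-form of $\SL_d$. It is the kernel of the reduced norm on a group $G^\sharp$ of one of two kinds. In the inner case $G^\sharp=A^\times$, for a division algebra $A$ of degree $d$ over $k'=k$. In the outer case $d\ge3$, and $G^\sharp$ is the unitary group of an involution of the second kind on a central simple algebra $A$ of degree $d$ over a separable quadratic extension $k'$. Put $T=G^\sharp/G$. Let $\Xi$ be generated by a central id\`ele of non-zero degree in the inner case, and let it be trivial in the outer case. Then $G^\sharp(k)\Xi\bs G^\sharp(\A)$ is compact, and the smooth functions on it form a direct sum of irreducible unitary representations $\pi$.

In both parts of Theorem \ref{T1} there is a place $\theta$, split in $k'$, such that $G^\sharp(k_\theta)$ is the multiplicative group of a division algebra of degree $d$. In (b) this is the hypothesis. In (a), the algebra $A$ is not split, because Hermitian forms in three or more variables over $k'$ are isotropic. It can ramify only at split places, and there it is a division algebra since $d$ is prime.

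\subsection{Galois parameters and weights}

Fix an isomorphism $\bar\Q_\ell\cong\C$, with $\ell\ne\operatorname{char}k$. A number of absolute value $q_v^{w/2}$ is said to have weight $w$ at $v$. A \emph{string} of length $s$ centered at $w$ is the set $\{w+s-1,w+s-3,\dots,w-s+1\}$. We use the following results.

\begin{enumerate}
\item To $\pi$ is attached a global parameter which matches its Satake parameters at all unramified places \cite[Thm.~12.3]{VL}. Its restriction to the Galois group of $k'$ is a semisimple $d$-dimensional representation $\sigma$.

\item The semisimplification of $\sigma$ at $\theta$ is that of the parameter of the local Jacquet-Langlands transfer of $\pi_\theta$ (\cite{GL}, \cite[Thms.~A, D]{LH}). So it equals $\bigoplus_{j=1}^s\varrho\,|\cdot|^{(s+1)/2-j}$, where $s\mid d$ and $\varrho$ is irreducible of dimension $d/s$ and weight $0$. If $\pi_\theta$ is a character then $s=d$.

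\item Every irreducible constituent of $\sigma$ is pure of some weight $w$ \cite[VII.6]{LL}. At any place, its Frobenius weights form a union of strings centered at $w$ \cite[1.8.4]{De}.

\item If the Satake parameters of a unitary spherical representation of $\operatorname{GL}_d$ have integral weights, then these weights form a union of strings centered at $0$. A single string occurs only for characters. This follows from \cite{Ta}, since complementary series contribute non-integral weights.
\end{enumerate}

\begin{prop}\label{pure}
If $s\in\{1,d\}$ and $G(\A)$ acts non-trivially on $\pi$, then $\sigma$ is irreducible of weight $0$. In particular $\pi$ is tempered at every unramified place.
\end{prop}

\begin{proof}
Choose a place $u$, split in $k'$, where $G^\sharp$ and $\pi$ are unramified. By strong approximation $\pi_u$ is not a character. If $\sigma$ is irreducible, then its weight is $0$ because $\pi_u$ has unitary central character. This settles the case $s=1$.

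Let $s=d$, and suppose that $\sigma$ has at least two constituents $\sigma_i$, of dimensions $d_i$ and weights $w_i$. The weights of $\sigma$ at $\theta$ are $d-1,d-3,\dots,1-d$, each occurring once. Two strings with the same center either overlap or contain weights differing by $1$. So by (3) each $\sigma_i$ contributes exactly one string, and these strings cut the full string into consecutive pieces. Numbering them from the top, we find that the $w_i$ are decreasing integers, with
$$w_1=d-d_1\ge1,\qquad w_1-w_2=d_1+d_2 .$$

The Satake parameters of $\pi_u$ have the weights $w_i$, with multiplicities $d_i$. By (4), $w_1-2$ is one of these weights. Hence $d_1+d_2\le2$, so $d_1=1$ and $w_1=d-1$. The string through $w_1$ in (4) then has length $d$. So $\pi_u$ is a character, a contradiction.
\end{proof}

\subsection{Passing to the lattice}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\Gamma$ have level $U$, and let $\rho$ be an irreducible infinite-dimensional spherical representation in $C^\infty(\Gamma\bs\GG)$. Its restriction to $G(F)$ is a finite direct sum of irreducible representations. Pulling functions back to $G(F)$ and using strong approximation, we embed one summand $\rho_0$ in $C^\infty(G(k)\bs G(\A))^U$.

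The space $G(k)\bs G(\A)$ is a closed subset of $G^\sharp(k)\Xi\bs G^\sharp(\A)$, so restriction of smooth functions is onto. It remains onto on the invariants of the compact group $G(k_\theta)$. Hence $\rho_0$ occurs in the restriction of $\pi_{v_0}$ for some $\pi$. In case (b) we can choose $\pi$ with a $G(k_\theta)$-fixed vector, and then $\pi_\theta$ is a character.

The irreducible representations $\pi_{v_0}$ and $\rho$ of $G^\sharp(F)$ share a constituent over $G(F)$. So $\pi_{v_0}\cong\rho\otimes(\chi\circ\Nrd)$ for a character $\chi$ of $T(F)$. The maximal compact subgroup of $T(F)$ embeds in the profinite abelian group $T(\A)/T(k)\Nrd(\Xi)$. After twisting $\pi$ by a character of this group, we may therefore assume that $\chi$, and so $\pi_{v_0}$, is unramified.

In case (a) we have $s\in\{1,d\}$ because $d$ is prime, and in case (b) we have $s=d$. Since $\rho$ is infinite-dimensional, Proposition \ref{pure} applies. So $\pi_{v_0}$ is tempered, and hence so is $\rho$.
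\end{proof}

Three split types remain undecided. In types $D_4$ and $E_6$ there are global forms with non-trivial Tits algebras in which we know of no large $k$-subgroup. In type $B_3$ only finitely many commensurability classes can contain Ramanujan lattices, but Lemma \ref{fact} fails because $\Spin_7=G_2\cdot\Spin_6$. We do not know whether level structures coming from $G_2$ can give an infinite Ramanujan family.

\end{document}
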